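# The Logarithmic Light Cone of the Tripartite Information in the XXZ-Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerics on up to 14 spins suggest that the tripartite information of the random-field XXZ-chain spreads logarithmically and then settles on a plateau. We prove this at strong disorder $W$, for every nonzero anisotropy, every chain length and all times up to $\exp(W^a)$. Neither l-bits nor any property of the level statistics is assumed. The signal reaches a large distance $d$ at the time $W^{(5/3+o(1))d}$, with matching upper and lower bounds. For two-spin subsystems of a long chain, the plateau tends to $(2-\log_2e)/4$ bits at every distance. The main tool is an exact renewal equation for the l-bit couplings, which excludes cancellations over distances as large as a power of $W$.

## I. Introduction

Unitary dynamics conserves information but can hide it from local measurements. The tripartite information $I_3$ measures this scrambling without a choice of observables [1]. Bölter and Kehrein [2] computed it for the random-field Heisenberg chain with $L\le14$. At strong disorder they saw an arrival time exponential in the distance, as also found in Ref. [3], followed by a reduced plateau. They left open why this plateau depends on the subsystem size.

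Rigorous work has concentrated on upper bounds for the spreading. A logarithmic bound follows from local integrals of motion (l-bits) [4]. These have been constructed under the unproved assumption of limited level attraction [5–7], including for an XXZ-chain with random bonds [7]. Without that assumption, De Roeck *et al.* [8] diagonalize resonance-free stretches with an unspecified decay exponent, and Elgart and Klein [9] treat fixed low-energy windows for $\Delta>1$. None of these results shows that a signal arrives.

The arrival time has been estimated perturbatively. Typical l-bit couplings are commonly expected to decay as $W^{-2d}$ [10]. Kim and Kim [11] observed that each staggered spin pair between two l-bits lowers the leading order in the hopping. Our order counting builds on their observation. A leading order is not a lower bound, however, and ordinary perturbation theory is controlled only for $d\lesssim\log W$, where the bare many-body level spacing still exceeds the coupling.

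In this paper we prove matching bounds up to $d=W^a$, that is, up to stretched-exponential times, uniformly in $L$. They give the slope of the light cone, the shape of its front and the height of the plateau, for the model and ensemble of Ref. [2].

Sec. II evaluates $I_3$ for pure dephasing, and Sec. III reduces the chain to that case. Sec. IV treats the XX-chain. The main result is stated and derived in Sec. V and discussed in Sec. VI. Three lemmas are proved in the appendices.

## II. Tripartite Information and Dephasing

Let $L\ge d+4$ be even. As in Ref. [2], the input subsystem is $\mathcal A=\{1,2\}$ and the output subsystem is $\mathcal C=\{c,c+1\}$, with $c=d+3$. Their complements are $\mathcal B$ and $\mathcal D$. A magnetization-conserving unitary $U$ defines the state

$$|U\rangle\propto\sum_\sigma|\sigma\rangle_{\mathcal{AB}}\otimes U|\sigma\rangle_{\mathcal{CD}},$$

where $\sigma$ runs over the spin configurations of zero magnetization. We write $\langle\cdot\rangle$ for the uniform average over these. With $I_3=I(\mathcal A{:}\mathcal C)+I(\mathcal A{:}\mathcal D)-I(\mathcal A{:}\mathcal{CD})$ in bits, the signal and its running average are

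$$\Sigma(t)=I_3(0)-I_3(t),\qquad \bar\Sigma(T)=\frac1T\int_T^{2T}\Sigma(t)\,dt .$$

The quantity plotted in Ref. [2] is $\Sigma$ divided by its Haar value.

We need two general properties.

1. If $V$ conserves the magnetization and acts trivially on $\mathcal A$, then $U$ and $UV$ have the same $I_3$. Indeed, their states differ by the unitary $V^T$ on $\mathcal B$.
2. Changing $U$ by $\eta$ in operator norm changes $I_3$ by $O(\eta\log(1/\eta))$, uniformly in $L$. This follows from the Alicki–Fannes–Winter bound [12]. At trace distance $\eta$, the conditional entropies $S(\mathcal A|X)$ differ by at most $2\eta\log_2\dim\mathcal H_{\mathcal A}+(1+\eta)h_2(\eta/(1+\eta))$, where $h_2$ is the binary entropy.

Now let $U=e^{-it\mathcal E}$ with $\mathcal E$ diagonal. Let $T_{\mathcal A}$ and $T_{\mathcal C}$ flip both spins of $\mathcal A$ and of $\mathcal C$, respectively, and put

$$J(\sigma)=\mathcal E(T_{\mathcal A}T_{\mathcal C}\sigma)-\mathcal E(T_{\mathcal A}\sigma)-\mathcal E(T_{\mathcal C}\sigma)+\mathcal E(\sigma).\tag{1}$$

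Let $\Omega$ be the set of configurations in which both $\mathcal A$ and $\mathcal C$ hold antiparallel spins.

The reduced state on $\mathcal{AC}$ is diagonal and constant in time. The reduced state on $\mathcal{AD}$ is block diagonal in the spins outside the two pairs. The magnetization constraint also makes it block diagonal in the magnetization of each pair. A block is pure unless it belongs to $\Omega$, in which case its normalized eigenvalues are $\cos^2(tJ/4)$ and $\sin^2(tJ/4)$. Therefore

$$\Sigma(t)=\big\langle 1_\Omega\,h_2\big(\sin^2(tJ/4)\big)\big\rangle.\tag{2}$$

The mean of $h_2(\sin^2x)$ over a period and the weight of $\Omega$ are

$$s_*=2-\log_2e,\qquad p_L=\frac{L(L-2)}{4(L-1)(L-3)}.$$

## III. Many-Body Localization

The Hamiltonian is

$$H=\sum_{j=1}^{L-1}\big(S^x_jS^x_{j+1}+S^y_jS^y_{j+1}+\Delta S^z_jS^z_{j+1}\big)-\sum_{j=1}^Lh_jS^z_j,$$

with independent fields uniform in $[-W,W]$. We set $\varepsilon=1/W$, $\xi_j=-h_j/W$ and $H_0=\sum_j\xi_jS^z_j$. Constants $C$ depend only on $\Delta$ and may change from line to line. The exponent $a>0$ is fixed last. For $n\le W^a$, each factor $n^C$ below is then as small a power of $W$ as needed.

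Let $|X|$ be the largest absolute row or column sum of $X$ in the spin basis. This norm is submultiplicative and dominates the operator norm.

A *family* assigns an operator $X^\Lambda$ on $\Lambda$ to each interval $\Lambda\subset[1,N]$. Inclusion–exclusion gives unique *terms* $X_I$, supported on intervals $I$, with $X^\Lambda=\sum_{I\subset\Lambda}X_I$. Define

$$\|X\|_\rho=\sum_I\rho^{|I|}|X_I|,$$

where $|I|$ counts bonds. A family is *anchored* at a site if the interval of every nonzero term contains that site.

**Lemma 1.** Let $C\le n\le W^a$, $N\le n$ and $\rho=Wn^{-50}\ge W^{4/5}$. With probability at least $1-1/n$, every subchain Hamiltonian $H^\Lambda/W$ is brought to a diagonal form $E^\Lambda$ by a real orthogonal, magnetization-conserving $U^\Lambda$, with the following properties.

- (a) $|U^\Lambda-1|\le n^{-10}$ and $\|E-H_0\|_\rho\le n^{-10}$.
- (b) If $\tau\ne\tau'$ differ only within an interval of $q$ bonds, then $|E^\Lambda(\tau)-E^\Lambda(\tau')|\ge\delta_q:=n^{-3}32^{-q}$.
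- (c) For $O\in\{S^\pm,S^z\}$, the dressed spin $\tilde O_y^\Lambda=(U^\Lambda)^TO_yU^\Lambda$ is anchored at $y$. The junction rotation $R^\Lambda=(U^{\Lambda\cap[1,b]}\otimes U^{\Lambda\cap[b+1,N]})^TU^\Lambda$ is anchored at $b$. Both have $\|\cdot\|_\rho\le2$. They are set to zero when $\Lambda$ misses the anchor.

This is a short-chain version of the construction in Ref. [8]. We prove it in App. A because we need the nearly optimal rate $\rho$.

**Proposition 2.** For large $W$, apply Lemma 1 with $n_1=\lfloor W^a\rfloor$ to the first $\min(L,n_1)$ sites. Put $N'=L$ if $L\le n_1$, and $N'=\lfloor n_1/2\rfloor$ otherwise. Then for every $d$ and all $t\le2\exp(W^a)$, the signal of the full chain obeys Eq. (2) with $\mathcal E=WE^{[1,N']}$, up to an error $C/n_1$. If $L\le n_1$, this holds for all $t$.

*Proof.* Conjugate $H$ by the diagonalizer of these sites. By (a), this changes $e^{-iHt}$ by at most $2n_1^{-10}$. Let $E_{\mathcal A}$ be the sum of the terms $E_I$ with $I\subset[1,N']$ that meet $\mathcal A$.

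If $L>n_1$, discard all other terms $E_I$ that meet $\mathcal A$. Also discard the terms of the dressed bond $(n_1,n_1+1)$ that meet $[1,N']$. Each discarded term spans at least $n_1/2-2$ bonds. The evolution therefore changes by at most $CtW\rho^{-(n_1/2-2)}$, which is negligible.

What remains is $WE_{\mathcal A}+H_2$. Here $H_2$ commutes with $E_{\mathcal A}$, conserves the magnetization and acts trivially on $\mathcal A$. Properties 1 and 2 give the claim, since $E_{\mathcal A}$ and $E^{[1,N']}$ have the same difference (1). ∎

## IV. Non-interacting XX-Chain

For $\Delta=0$, the Jordan–Wigner transformation makes $E^\Lambda(\sigma)$ a sum of one-particle energies, one for each up spin. Hence $J=0$, and Proposition 2 gives $\Sigma=O(W^{-a})$ at every distance. This agrees with the zero-velocity bound of Ref. [13].

Two free-fermion quantities will be needed for the interacting chain. Consider an XX segment $[u,v]$ with fields $\xi_j$, and omit the common factor $(\varepsilon/2)^{2(v-u)}$.

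Flipping the label at $u$ changes the magnetization at $v$ by plus or minus the weight of orbital $u$ on site $v$. At lowest order this weight is

$$\Phi_{u\to v}=\prod_{j\in[u,v],\,j\ne u}(\xi_u-\xi_j)^{-2}.\tag{3}$$

The weight $\Phi_{v\to u}$ is defined by reflection.

The response $\partial_{\xi_u}\partial_{\xi_v}E$ is the contour integral of the squared end-to-end Green function around the occupied levels. At lowest order it is

$$\chi_{[u,v]}=\sum_{i:\ \sigma_i=\uparrow}\operatorname*{Res}_{z=\xi_i}\ \prod_{j=u}^v(z-\xi_j)^{-2}.\tag{4}$$

Suppose the segment has $i\ge1$ up spins, all with field $-1$, and $j\ge1$ down spins, all with field $+1$. Then $\chi$ is the coefficient of $w^{2i-1}$ in $(2-w)^{-2j}$, so it is strictly positive.

## V. Scrambling in the XXZ-Chain

Call a bond with antiparallel spins a *wall*. Let $k(\sigma)$ be the largest number of site-disjoint walls among the $d$ spins between $\mathcal A$ and $\mathcal C$. Define

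$$F(T)=\big\langle 1_\Omega\,1\big[W^{2d-k(\sigma)}\le T\big]\big\rangle .$$

**Theorem 3.** Fix $\Delta\neq0$. There are $a,C>0$ with the following property. Let $L\ge d+4$ be even, let $n$ be an integer with $\max\{C,20(d+4)\}\le n\le W^a$, and put $\Xi=n^{C(d+\log n)}$. With probability at least $1-Cn^{-1/2}$, for all $0<T\le\exp(W^a)$,

$$|\Sigma(T)|\le F(\Xi T)+Cn^{-1/2},$$

$$|\bar\Sigma(T)-s_*F(T)|\le F(\Xi T)-F(T/\Xi)+Cn^{-1/2}.$$

If $L\le W^a$, there is no upper limit on $T$.

The function $F$ is easy to evaluate. Choosing walls greedily from the left is optimal. For independent spins, each chosen wall uses one site plus a geometrically distributed number of further sites. Thus

$$\Pr(k\ge q)=\Pr\big(\mathrm{Bin}(d-q,\tfrac12)\ge q\big).\tag{5}$$

So $k/d$ concentrates exponentially at $1/3$, with Gaussian fluctuations of $k$ of variance $2d/27$. By Stirling's formula, the law of $d$ spins at zero magnetization has density at most $C\sqrt{d+1}$ relative to independent spins. The concentration therefore holds for every $L$.

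**Corollary 4 (light cone and plateau).** For every $\eta>0$ there are $a',d_0,W_0>0$ with the following property. For $W\ge W_0$, every $d\ge d_0$ and every even $L\ge d+4$, with probability at least $1-\eta$, all times $T\le\exp(W^{a'})$ satisfy

$$|\Sigma(T)|\le\eta\quad\text{if }T\le W^{(5/3-\eta)d},$$

$$|\bar\Sigma(T)-s_*p_L|\le\eta\quad\text{if }T\ge W^{(5/3+\eta)d}.$$

*Proof.* For $d\le W^{a'}$ take $n=20(d+4)$. Then $\Xi\le W^{\eta d/2}$ if $a'$ is small, and the concentration of $k$ gives the claim. For larger $d$ we have $T\le e^d$, so the second statement is empty. The first follows from Proposition 2, because Lemma 1(a) gives $|J|\le4W^{1-4(d+1)/5}$. ∎

The theorem also resolves the front in two limits.

- For fixed $d$, take $n=\lfloor\log W\rfloor$, so that $\Xi=W^{o(1)}$. As $W\to\infty$, the signal becomes the staircase $s_*F$ in the variable $\log T/\log W$. Its steps lie at integers between $3d/2$ and $2d$.
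- Let $d\to\infty$ with $d/L\to0$ and $\sqrt d\log d=o(\log W)$. Then $\bar\Sigma\big(W^{5d/3+x\sqrt{2d/27}}\big)$ converges in probability to $s_*/4$ times the standard normal distribution function of $x$.

### A. Renewal equation

Work on $N=\min(L,n)$ sites, on the event of Lemma 1, and fix $\sigma$. Let $T_2=T_{\mathcal A}$. For $x\ge3$ let $T_x$ flip spin $x$. Let $m_y(\tau)$ be the magnetization at $y$ in the eigenstate $\tau$ of the chain $[1,y]$. For $2\le x\le y<c$ define

$$G(x,y)=m_y(T_x\sigma)-m_y(\sigma).$$

For $x<c$, let $G(x,c)$ be the mixed difference (1) of $E^{[1,N]}$ with $T_x$ in place of $T_{\mathcal A}$. Put $G(c,c)=1$. The coupling we want is $J_N=WG(2,c)$.

Since $|G(y,y)|=1+O(n^{-10})$, there is a unique kernel $K$ with

$$G(x,y)=\sum_{x<u\le y}K(x,u)\,G(u,y),\qquad x<y\le c.\tag{6}$$

This is an equation of Ornstein–Zernike type [14]. The key fact is that $K$ decays by two powers of $\varepsilon$ per site, which is faster than the typical $G$.

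**Lemma 5.** For all $2\le x<u\le c$, $\ |K(x,u)|\le(n^C\varepsilon)^{2(u-x)-1}$.

For $y<c$, let $k(x,y)$ be the largest number of disjoint walls in $[x+1,y]$. Put $k(x,c)=k(x,c-1)+1$ and $\nu(x,y)=2(y-x)-k(x,y)$. Let $r=\lceil C_0\log n\rceil$, where the absolute constant $C_0$ is chosen below.

**Lemma 6.** For each $\sigma$, with probability at least $1-C/n$, all pairs with $0<y-x\le3r$ satisfy

$$n^{-Cr}\varepsilon^{\nu(x,y)}\le|G(x,y)|\le(n^C\varepsilon)^{\nu(x,y)}.$$

These lemmas are proved in Apps. B and C.

### B. From short to long distances

We join the short-distance bounds in the spirit of the avalanche principle for matrix products [15].

Call $j$ a *pivot* if the spins $j-2,\dots,j+3$ read ↑↑↓↑↓↓ or ↓↓↑↓↑↑. The pivot lies *inside* $(x,y)$ if these six sites do. Put $\theta=1/400$. Call $\sigma$ *typical* if every interval $(x,y)\subset[2,c]$ with $y-x\ge r$ has at least $\theta(y-x)$ pivots inside.

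For independent spins, disjoint six-site blocks show one of the two patterns independently, each with probability $1/32$. By Chernoff's bound and the density bound above, atypical configurations have weight at most $1/n$ if $C_0$ is large. We also require $\theta r\ge2$.

**Proposition 7.** For typical $\sigma$, on the event of Lemma 6,

$$\big|\log\big(|J_N(\sigma)|\,W^{2d-k(\sigma)}\big)\big|\le C(d+\log n)\log n .$$

*Proof.* Iterating Eq. (6) writes $G(x,y)/G(y,y)$ as a sum over increasing paths from $x$ to $y$, with a factor $K$ for each step. Say that a step $x\to u$ *gains* if $u=c$ or if $[x+1,u]$ contains a wall. For a suitable $Z=n^C$,

$$|K(x,u)|\le(Z\varepsilon)^{2(u-x)-1[\text{the step gains}]}.\tag{7}$$

For gaining steps this is Lemma 5. Any other step is shorter than $r$ by typicality, and all pairs $x'<y'$ within it have $\nu=2(y'-x')$. Solving Eq. (6) for $K$ and using Lemma 6 then gives Eq. (7).

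Put $\phi(y)=2y-k(2,y)$ and define

$$g(x,y)=\varepsilon^{\phi(x)-\phi(y)}\,\frac{G(x,y)}{G(y,y)},\qquad f(y)=g(2,y).$$

We have $k(2,y)-k(2,x)\ge k(x,y)$, with equality if $x=2$ or if $(x,x+1)$ is not a wall. For such a starting point $w$, Lemma 6 gives, after enlarging $Z$,

$$Z^{-r}\le|g(w,y)|\le Z^r,\qquad w\le y\le w+3r.\tag{8}$$

*Weight of a path.* A path from $x$ to $y$ contributes at most $Z^{2(y-x)}\varepsilon^{j}$ to $|g(x,y)|$, where $j$ is the number of pivots inside $(x,y)$ that it skips. To see this, choose one wall in each gaining step that does not end at $c$. These walls are disjoint. A skipped pivot lies in the same step as its right neighbour, so at most one of its three walls has been chosen. Taking the two outer walls instead keeps the collection disjoint and enlarges it. Hence the number of gains is at most $k(x,y)-j$.

*Ratio bound.* We show by induction on $y'$ that

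$$Z^{-3r}\le|f(y')/f(y)|\le Z^{3r},\qquad 2\le y<y'\le\min(y+r,c).\tag{9}$$

For $y\le2r+2$ this follows from Eq. (8). Otherwise typicality provides $w\in(y-2r,y-r)$ such that $(w,w+1)$ is not a wall. Consider

$$D=f(y')\,g(w,y)-f(y)\,g(w,y').$$

Split each path that starts at $2$ at its last point $x<w$. The initial parts sum to $f(x)$, and $|f(x)|\le Z^{6(y-x)}|f(y)|$ by induction. The rest is a pair of paths starting at $x$ and $w$ and ending at $y$ and $y'$ in either order. Pairs with a common point cancel in $D$, by exchanging their tails at the first such point [16].

In a remaining pair, every pivot inside $(x,y)$ is skipped by one of the two paths and lies inside its range, with at most one exception next to $w$. Since $y'-x\le2(y-x)$, there are at most $2\cdot16^{y-x}$ pairs. Each has weight at most $Z^{8(y-x)}\varepsilon^{\theta(y-x)-1}$. For small $a$ it follows that

$$|D|\le2|f(y)|\sum_{j\ge r}\big(16Z^{14}\varepsilon^{\theta/2}\big)^j\le\tfrac12Z^{-r}|f(y)|.$$

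Together with Eq. (8), this proves Eq. (9).

Finally, $f(2)=1$, so $\big|\log|f(c)|\big|\le3(d+1+r)\log Z$. The claim follows from $J_N=f(c)\,W^{-(2d-k(\sigma))}$. ∎

*Proof of Theorem 3.* The applications of Lemma 1 with $n$ and with $n_1$ give the same $E^{[1,N]}$, because two eigenvectors close to the same basis vector have the same eigenvalue. By Lemma 1(a), the coupling $J$ of Proposition 2 then differs from $J_N$ by at most $4W^{3-2n/5}$. As $n\ge20(d+4)$, this is negligible against the bound $|J_N|\ge W^{-3d-\log n}$ from Proposition 7.

The expected weight of configurations for which Proposition 7 fails to apply is at most $C/n$. By Markov's inequality, with probability $1-Cn^{-1/2}$, all but a fraction $n^{-1/2}$ of the configurations obey

$$n/\Xi\le|J(\sigma)|\,T_\sigma\le\Xi/n,\qquad T_\sigma=W^{2d-k(\sigma)}.$$

Consider the term of such a $\sigma\in\Omega$ in Eq. (2). If $T_\sigma>\Xi T$, it is $O(1/n)$ for all $t\le2T$. If $T_\sigma\le T/\Xi$, its average over $[T,2T]$ is $s_*+O(1/n)$. All terms lie in $[0,1]$. Summing gives both bounds. ∎

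## VI. Discussion

At strong disorder, the front of the tripartite information moves as $d\simeq\frac35\log t/\log W$. This is faster than the estimate $W^{-2d}$ for the couplings [10] suggests, because a typical configuration has one usable wall per three sites. For the Néel state, the same order counting gives the exponent $3/2$, close to the numerical value $1.55$ of Ref. [11].

The plateau $s_*p_L$ is independent of $d$ and of $\Delta\ne0$. It equals about $0.169$ bits for $L=12$ and $0.139$ bits for $L\to\infty$, whereas it vanishes for $\Delta=0$. It therefore separates many-body from Anderson localization by a finite amount, however strong the disorder.

For one-spin subsystems, every block in Sec. II is pure, and Proposition 2 gives a vanishing signal. This accounts for the dependence on subsystem size seen in Ref. [2]. At fixed total magnetization, dephasing is visible only between subsystem states of equal magnetization.

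The exponent $a$ is small and the required $W$ is very large, so the theorem does not cover the disorder strengths used in simulations. For $L>W^a$, it says nothing beyond the time $\exp(W^a)$. In particular, it does not decide whether localization persists forever in the infinite chain.

## Appendix A: Diagonalization

We prove Lemma 1. Terms on disjoint intervals commute, so $\|[X,Y]\|_\rho\le2\|X\|_\rho\|Y\|_\rho$. For families with a common anchor, $\|XY\|_\rho\le\|X\|_\rho\|Y\|_\rho$. In this appendix, $|X|$ is replaced by $\sup_\xi(|X|+\max_j|\partial_{\xi_j}X|)$, which is also submultiplicative.

**Iteration.** Choose smooth odd functions $g_q$ with $g_q(\omega)=1/\omega$ for $|\omega|\ge\delta_q$ and $|g_q^{(j)}|\le C\delta_q^{-1-j}$ for $j\le3$. Split $H/W=E_0+V_0$ into its diagonal and off-diagonal parts. On each $\Lambda$ define

$$A_s(\tau,\tau')=-V_s(\tau,\tau')\,g_q(\omega^\Lambda),\qquad\omega^\Lambda=E^\Lambda_s(\tau)-E^\Lambda_s(\tau'),$$

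where $q$ is the diameter of the set on which $\tau$ and $\tau'$ differ. The next diagonal and off-diagonal parts are defined by

$$E_{s+1}+V_{s+1}=E_s+\sum_{j\ge1}\frac{j}{(j+1)!}(-\mathrm{ad}_{A_s})^jV_s .$$

This recursion is defined for all $\xi$. If all $|\omega^\Lambda|\ge\delta_q$, then $[E_s,A_s]=-V_s$ and the right side equals $e^{-A_s}(E_s+V_s)e^{A_s}$.

**One step.** Assume $\|E_s-H_0\|_{\rho'}\le1$, and fix a term $V_I$ with $I=[u,v]$. Its contribution to the term of $A_s$ on $[u',v']\supset I$ is $-V_I$, multiplied entrywise by the mixed difference of $g_q(\omega^{[u',v']})$ in $u'$ and $v'$. No difference is taken in an endpoint shared with $I$.

For $u'<u$, let $\alpha_{u'}$ be the total norm of the terms of $E_s$ that meet $I$ and start at $u'$. Define $\beta_{v'}$ likewise for right endpoints, and put $\alpha_u=\beta_v=1$. By the mean value theorem, the mixed difference and its field derivatives are bounded by

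$$C\delta_{|I|}^{-4}\big(|(E_s)_{[u',v']}|+\alpha_{u'}\beta_{v'}\big).$$

Both $\sum_{u'}\rho'^{\,u-u'}\alpha_{u'}$ and $\sum_{v'}\rho'^{\,v'-v}\beta_{v'}$ are at most $2$. Hence

$$\|A_s\|_{\rho'}\le Cn^{12}\|V_s\|_{2^{20}\rho'}.$$

**Convergence.** Take $\rho_s=2^{-20s}Wn^{-28}$ and $v_s=\|V_s\|_{\rho_s}$. Then $v_0\le n^{-26}$. Both $v_{s+1}$ and $\|E_{s+1}-E_s\|_{\rho_{s+1}}$ are at most $n^{13}v_s^2$. At $s_0=\lceil\log_2n\rceil$ we have $\rho_{s_0}\ge\rho$ and $v_{s_0}\le n^{-13n}$.

From then on, keep the weight fixed at $\rho$. This costs a factor $2^{20n}$ per step, and the iteration still converges quadratically. We obtain $\sum_s\|A_s\|_\rho\le n^{-12}$ and $\|E_s-H_0\|_\rho\le n^{-10}$. The total change of $E_s$ after $s_0$ is much smaller than $\delta_n$.

**Probability.** It now suffices that $|\omega^\Lambda|\ge2\delta_q$ for all $s\le s_0$. Enlarge the hull of the differing sites by $q$ sites on each side. Restricting $\Lambda$ to this interval changes $\omega^\Lambda$ by at most $2n^{-10}\rho^{-q-1}\le\delta_q$.

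After restriction there are at most $Cn(q+1)^216^q$ functions $\omega$ for each $s$ and $q$. Each has derivative $\pm1+O(n^{-10})$ in the field of a flipped spin, so $\Pr(|\omega|<3\delta_q)\le C\delta_q$. The union bound gives $Cn^{-2}\log n\le1/n$. This proves (a) and (b), with $U=e^{A_0}e^{A_1}\cdots$.

**Anchored families.** Conjugation by $e^{A_s}$ preserves the anchor and increases the norm by at most a factor $e^{2\|A_s\|_\rho}$. This treats $\tilde O_y$. For $R$, let $\bar A_s$ consist of the terms of $A_s$ that do not contain the bond $(b,b+1)$. Then $R$ arises from the identity by the successive maps $X\mapsto e^{-\bar A_s}Xe^{A_s}$. Their generators $X\mapsto[X,\bar A_s]+X(A_s-\bar A_s)$ have norm at most $3\|A_s\|_\rho$ on families anchored at $b$. This proves (c). ∎

## Appendix B: Decay of the Renewal Kernel

We prove Lemma 5. The idea is to combine label flips so that the mean field they exert across each bond vanishes. Any remaining influence needs a virtual excursion to the left and back, which costs two powers of $\varepsilon$ per site.

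Fix $x$. Put $\alpha_x=1$, $\alpha_u=-K(x,u)$ for $u>x$, and $\alpha_u=0$ for $u<x$. For $x\le b<c$ define

$$\nabla_bX=\sum_{u\le b}\alpha_u(T_uXT_u-X).$$

Let $\gamma=\rho/1024$. Let $M_b$ be the least number such that

$$|\nabla_b\tilde O_y^{[1,y]}(\tau,\tau')|\le M_b\gamma^{-(y-b-1)},\qquad|\nabla_bE^{[1,y]}(\tau)-\nabla_bE^{[1,y]}(\tau')|\le M_b$$

for all $b<y\le N$, all $O\in\{S^\pm,S^z\}$, and all $\tau,\tau'$ that agree with $\sigma$ on $[1,b]$. Put $M_b=0$ for $b<x$. Equation (6) gives

$$|\alpha_{b+1}|\le2M_b,\qquad \nabla_b(\tilde S^z_b)^{[1,b]}(\sigma,\sigma)=0\quad\text{for }b>x.\tag{B1}$$

**Weights.** Fix $b<y$. Let $p(\tau)$ be the first site in $[1,b]$ where $\tau$ differs from $\sigma$, or $b+1$ if there is none. Let $\Gamma$ be diagonal with entries $\gamma^{b+1-p(\tau)}$, and let $P$ project onto $p=b+1$. For operators on $[1,y]$ define the submultiplicative norm

$$[\![X]\!]=\inf\sum_{v=b+1}^y\rho^{v-b-1}|X_v|.$$

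The infimum runs over decompositions $X=\sum_vX_v$ with $X_v$ supported in $[1,v]$.

Write $R=R^{[1,y]}$ and $E=E^{[1,y]}$. Apart from the identity, the terms of $R$ live on intervals $[w,v]\supset\{b,b+1\}$. Such a term changes $p$ by at most $b+1-w$. Hence $[\![\Gamma^{\pm1}R\Gamma^{\mp1}]\!]\le2$, and likewise for $R^T$.

**Exact identities.** In the product eigenbasis of $[1,b]$ and $[b+1,y]$, the operator $H^{[1,y]}/W$ reads

$$\hat H=E^{[1,b]}+E^{[b+1,y]}+\varepsilon\big(\tfrac12\tilde S_b^+\tilde S_{b+1}^-+\tfrac12\tilde S_b^-\tilde S_{b+1}^++\Delta\tilde S_b^z\tilde S_{b+1}^z\big),$$

where each spin is dressed in its own half. We have $R^T\hat HR=E$.

For $u\le b$, let a prime denote conjugation by $T_u$. With $\omega_u=E^{[1,b]}(T_u\sigma)-E^{[1,b]}(\sigma)$, set

$$\Psi=\hat H'-\hat H-\omega_u,\qquad\Theta=E'-E-\omega_u,\qquad X=R^TR'-1.$$

Then $(E+R^T\Psi R)(1+X)=(1+X)(E+\Theta)$. The operator $\tilde O=\tilde O_y^{[1,y]}=R^T\tilde O_y^{[b+1,y]}R$ satisfies $(1+X)\tilde O'=\tilde O(1+X)$. Equivalently,

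$$\Theta-[E,X]=R^T\Psi R+R^T\Psi RX-X\Theta,\tag{B2}$$

$$\tilde O'-\tilde O=[\tilde O,X]-X(\tilde O'-\tilde O).\tag{B3}$$

Only terms that meet the support of $T_u$ survive in these differences. Lemma 1 therefore gives

$$[\![X]\!],\ [\![\Gamma^{-1}\Psi]\!],\ [\![\Theta\Gamma^{-1}]\!]\le C\gamma^{-(b+1-u)},\qquad|\tilde O'-\tilde O|\le4\rho^{-(y-u)}.\tag{B4}$$

For terms that cross the junction, this follows from their length. A diagonal term $E_I$ ending at $v\le b$ is cancelled by its share of $\omega_u$ unless $p(\tau)\le v$. In that case $\Gamma^{-1}\le\gamma^{-(b+1-u)}\rho^{|I|}$, which suffices.

Multiply Eq. (B2) by $\alpha_u$ and sum over $u$, denoting such sums by a bar. The result is $\bar\Theta-[E,\bar X]=Y$, where by Eq. (B4)

$$[\![\Gamma^{-1}Y\Gamma^{-1}]\!]\le CB,\qquad B=[\![\Gamma^{-1}\bar\Psi\Gamma^{-1}]\!]+\sum_{u\le b}|\alpha_u|\gamma^{-2(b+1-u)}.$$

**Bounding $M_b$ by $B$.** The diagonal part of this equation gives $|P\bar\Theta P|\le CB$, which controls the energy differences. Off the diagonal, $\bar X(\tau,\tau')=-Y(\tau,\tau')/(E(\tau)-E(\tau'))$.

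Orthogonality of $1+X$ gives $2\operatorname{diag}X=-\operatorname{diag}X^TX$, so $[\![\operatorname{diag}\bar X]\!]\le CB$. Write $\tilde O=\sum_wO_w$, with $O_w$ supported on $[w,y]$ and $|O_w|\le2\rho^{-(y-w)}$. An operator on $[1,v]$ commutes with $O_w$ unless $v\ge w$. Thus $\operatorname{diag}\bar X$ contributes at most $CnB\rho^{-(y-b-1)}$ to the summed Eq. (B3). By Eq. (B4), so does the last term of that equation.

It remains to bound $P[O_w,\bar X_{\rm off}]P$. Choose a decomposition $Y=\sum_vY_v$ with $\sum_v\rho^{v-b-1}|\Gamma^{-1}Y_v\Gamma^{-1}|\le CB$, and put $\delta=\delta_{y-b-1}$. There are three cases.

- If $w\le b+1$, the intermediate configuration has $p\ge w$. The contribution is at most $CB\rho^{-(y-w)}\gamma^{b+1-w}/\delta_{y-w}$.
- If $b+1<w\le v$, then $O_w$ commutes with $P$, and $Y_v$ contributes at most $4\rho^{-(y-v)}|PY_vP|/\delta$.
- If $v<w$, then $O_w$ commutes with $Y_v$ and only changes the energy denominator, by at most $\rho^{-(w-v)}$. So $Y_v$ contributes at most $2\rho^{-(y-v)}|PY_vP|/\delta^2$.

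The sum over $v$ and $w$ is at most $Cn^7B\gamma^{-(y-b-1)}$. Hence $M_b\le Cn^7\max_yB$.

**Bounding $B$ by earlier $M$'s.** The operator $\bar\Psi$ consists of the diagonal part $\nabla_bE^{[1,b]}-\nabla_bE^{[1,b]}(\sigma)$ and three products proportional to $\varepsilon(\nabla_b\tilde O_b)\otimes\tilde O_{b+1}$. The second factor of each product has $[\![\tilde O_{b+1}]\!]\le2$.

The $(\sigma,\sigma)$ entry of $\nabla_b\tilde S_b^\pm$ vanishes by magnetization conservation. That of $\nabla_b\tilde S^z_b$ vanishes for $b>x$ by Eq. (B1), and has modulus at most $1$ for $b=x$.

For any other entry $(\tau,\tau')$, let $p=\min(p(\tau),p(\tau'))\le b$. Split $\nabla_b$ into $\nabla_{p-1}$ and the terms with $u\ge p$, and put $M'_p=M_{p-1}+\sum_{u=p}^b|\alpha_u|$. Then

$$|(\Gamma^{-1}\nabla_b\tilde O_b\Gamma^{-1})(\tau,\tau')|\le CM'_p\,\gamma^{1-2(b+1-p)}.$$

For $\nabla_{p-1}$, this follows from the definition of $M_{p-1}$ and one factor of $\Gamma^{-1}$. For the other terms there are two possibilities. Either $p(\tau)=p(\tau')$, and both factors of $\Gamma^{-1}$ are small. Or $\tau$ and $\tau'$ differ at $p$, and the entries of $\tilde O_b$ and $\tilde O_b'$ are at most $2\rho^{-(b-p)}$.

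The same splitting bounds the weighted diagonal part by $CM_p'\gamma^{-2(b+1-p)}$. There are at most $4^{b+1-p}$ entries with a given $p$, and $\varepsilon\le1/\gamma$. Altogether,

$$M_b\le Cn^7\Big(\gamma^{-1}1[b=x]+\sum_{p\le b}M'_p\,(2/\gamma)^{2(b+1-p)}\Big).\tag{B5}$$

**Induction.** Put $\zeta=n^8/\gamma$. We claim that $M_b\le\frac12\zeta^{2(b-x)+1}$. For $b=x$ this is Eq. (B5). If it holds below $b$, then Eq. (B1) gives $M_p'\le2\zeta^{2(p-x)-1}$ for $x<p\le b$, and $M'_p\le2$ for $p\le x$. Equation (B5) then yields $M_b\le Cn^{7-16}\zeta^{2(b-x)+1}$, which closes the induction. Thus $|K(x,u)|\le2M_{u-1}\le\zeta^{2(u-x)-1}$. ∎

## Appendix C: Short Distances

We prove Lemma 6. Fix $x<y\le x+3r$, and write $\nu=\nu(x,y)\le6r$ and $k=k(x,y)$.

**Analyticity.** Restrict the chain that defines $G(x,y)$ to the window $[x-10r,y+1+10r]$, which has at most $25r$ sites. By Lemma 1, this changes $G$ by at most $C\rho^{-10r}\le C\varepsilon^{8r}$, which is negligible.

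Except with probability $n^{-3}$, all levels of $H_0$ in the window are separated by at least $n^{-3}3^{-25r}\ge n^{-C}$. Replace $\varepsilon$ by a complex variable $z$. By nondegenerate perturbation theory, the restricted $G(z)$ is then analytic and bounded by $C$ for $|z|\le z_0=n^{-C}$. At $z=\varepsilon$ the labels agree with those of Lemma 1, since the eigenvectors are close to basis vectors.

**Leading order.** Give each bond $j$ its own exchange coupling $\lambda_j$ and Ising coupling $\mu_j$. Every Taylor monomial of $G$ involves all bonds between $x$ and $y$, because cutting one of them makes $G$ vanish. A rotation by $\pi$ of all spins to the left of a bond shows that $G$ is even in each $\lambda_j$. So a bond of degree one carries just $\mu_j$. We call it a *link*.

The links cut the window into segments. At first order, a link adds to the energy the product of the magnetizations at its two ends. Applying this at each link shows that the coefficient factorizes over the segments. Each segment between two links contributes its end-to-end response $\partial_{\xi_u}\partial_{\xi_v}E$. If $y<c$, so does the segment after the last link.

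This response vanishes on a fully polarized segment, so each of these segments must contain a wall. There are therefore at most $k$ links, and $G(z)=\kappa z^\nu+O(z^{\nu+1})$. The Schwarz lemma gives the upper bound of Lemma 6.

At order $\nu$ there are exactly $k$ links. All other bonds of $[x,y]$ have degree two, and no bond outside $[x,y]$ appears. No factor $\mu_j^2$ occurs either. Indeed, by maximality of $k$, setting $\lambda_j=0$ inside a segment freezes a polarized piece at one of its ends, and its factor vanishes.

All segments are thus XX segments, and Eqs. (3) and (4) give

$$\kappa=\pm\Delta^k4^{-(y-x-k)}\sum\Phi_{x\to v}\Big(\prod\chi\Big)\Phi_{c\to u}.$$

The sum runs over the admissible positions of the links. The first segment is $[x,v]$, and the factor for a last segment $[u,c]$ is present only if $y=c$.

Set $\xi_j=-1$ on the up spins and $\xi_j=+1$ on the down spins, except that $\xi_x=\xi_c=0$. By Sec. IV, every summand is then positive. So $\kappa$ is not identically zero.

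**Size of $\kappa$.** Multiplying the sum by $\prod_{x\le i<j\le y}(\xi_i-\xi_j)^3$ gives a nonzero polynomial $Q$ with integer coefficients. It has at most $3r+1$ variables and degree at most $9r$ in each.

For every complex $w$, $\mathbb E|\xi-w|^{-1/2}\le2$. Factor $Q$ in one variable, apply Hölder's inequality, and repeat with the leading coefficient. This gives $\mathbb E|Q|^{-1/(18r)}\le2^{3r+1}$. By Markov's inequality and $r=O(\log n)$, we have $|\kappa|\ge n^{-Cr}$ except with probability $n^{-3}$.

**Higher orders.** A Cartan-type estimate shows that these rarely cancel the leading term. Let $\bar\xi=\max_j|\xi_j|$ over the window. It is independent of the direction $\hat\xi=\xi/\bar\xi$ and has density at most $25r$. On the two events above, $\bar\xi\ge n^{-C}$.

By homogeneity, $G(\varepsilon,\xi)=G(\varepsilon/\bar\xi,\hat\xi)$, with an extra factor $\bar\xi$ if $y=c$. The gap bound and the bound $|\kappa|\ge n^{-Cr}$ also hold at $\hat\xi$. Fix such a direction and put

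$$\psi(w)=\frac{G(z_0w,\hat\xi)}{Cw^\nu}.$$

This function is analytic and bounded by $1$ on the unit disc, and $|\psi(0)|\ge n^{-Cr}$. We need its value at $w=\varepsilon/(\bar\xi z_0)\le W^{-1/2}$.

Let $\psi$ have $j_0$ zeros in $|w|\le W^{-1/4}$. Jensen's formula gives $|\psi(0)|\le W^{-j_0/4}$, so $j_0\le r$ for small $a$. Divide out the Blaschke factors of these zeros. By Harnack's inequality, the quotient has modulus at least $|\psi(0)|^2$ on $|w|\le W^{-1/2}$.

If $w$ is at least $W^{-2}$ away from the zeros, the Blaschke product has modulus at least $W^{-3j_0}\ge|\psi(0)|^{12}$. Then $|\psi(w)|\ge|\psi(0)|^{14}$, and so $|G|\ge n^{-Cr}\varepsilon^\nu$.

Since $|dw/d\bar\xi|\ge\varepsilon$, the excluded values of $\bar\xi$ have probability at most $50r^2/W\le n^{-3}$. A union bound over the at most $n^2$ pairs $(x,y)$ completes the proof. ∎
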